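# Dual cones and the first selection lemma

Claude

*Autonomous unpublished manuscript*

**Contents.** 0. Introduction. 1. Faces, dual cones and the Laplace transform. 2. Thin partitions of a convex body. 3. Fibers in terms of dual cones. 4. Applications to heavily covered points.

## 0. Introduction

**A. The problem and the results.** The simplices spanned by a large finite set in $\mathbb R^d$ must overlap heavily. The *first selection lemma*, due to Boros and Füredi [BF] in the plane and to Bárány [Ba] in general, says that for any $n$ points, some point of $\mathbb R^d$ lies in at least $(c_d-o(1))\binom n{d+1}$ of the $d$-simplices they span, where $c_d>0$. Let $c_d$ denote the best such constant. Gromov [G2] extended the lemma to continuous maps from the $d$-skeleton of the simplex with $n$ vertices to $\mathbb R^d$. Let $c_d^{\rm top}$ be the best constant in that setting. It is known that

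$$
\frac{2d}{(d+1)\,(d+1)!}\ \le\ c_d^{\rm top}\ \le\ c_d\ \le\ \frac{(d+1)!}{(d+1)^{d+1}} .\tag{0.1}
$$

The lower bound is Gromov's. The upper bound is due to Bukh, Matoušek and Nivasch [BMN], who conjectured that it is the value of $c_d$.

The two ends of (0.1) agree only for $d\le2$. Gromov's method was refined by Matoušek and Wagner [MW] and by Král', Mach and Sereni [KMS]. For $d=3$ this gives about $0.075$, against the conjectured $0.09375$. For large $d$, all lower bounds known to us have the form $e^{-(1+o(1))\,d\log d}$, while the upper bound is $e^{-(1+o(1))\,d}$.

We prove the conjecture in every dimension, together with its topological form (Theorem 4.2 and Corollary 4.3):

$$
c_d\ =\ c_d^{\rm top}\ =\ \frac{(d+1)!}{(d+1)^{d+1}} .
$$

The lower bound holds for each $n\ge d+1$, with no error term.

We also treat the colored problem, where the $d+1$ vertices come from $d+1$ different sets. Here Karasev [Ka] obtained the proportion $1/(d+1)!$, and Jiang [Ji] raised it to the left side of (0.1). We obtain $4^{-d}$ (Theorem 4.4). So the colored constant is $e^{-\Theta(d)}$, although we do not determine it exactly.

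**B. Pattern of the proof.** The first step below resembles the description of the Fourier–Sato transform by Finkelberg, Kapranov and Schechtman [FKS, §4]. There a covector $f$ selects the faces on which $f\ge0$, and the stalk of the transform at $f$ is assembled from the selected faces. Data on faces thus become data on convex cones in the dual space. We work with a measure in place of a sheaf, and with the Laplace transform in place of the Fourier–Sato transform. No theorem about perverse sheaves is needed.

1. The selection rule turns a map defined on a polytope into a map defined on the dual cone. The dual cone carries a natural log-concave measure.
2. We cut the dual cone into convex cells which are nearly $(d+1)$-dimensional and whose barycenters all select faces meeting one and the same fiber.
3. The total mass of the cells selecting a given face is bounded by the Laplace transform of the dual cone. So many different faces must be selected.

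The partition in step 2 is Gromov's, from his proof of the waist inequality [G1]; see also Memarian [Me]. Klartag [Kl] used it to obtain waist inequalities for convex bodies, and our Proposition 2.4 is a weighted variant of the estimate on one cell used in that theory. The use of Jensen's inequality at the barycenter is familiar from Fradelizi [Fr]. What is added here is the passage to the dual cone and the estimate in step 3, which loses nothing in the limit.

**C. Structure of the paper.** In §1 we set up the selection rule and attach weights to faces. In §2 we construct the partition, with a full proof, and estimate an integral over one cell. In §3 we deduce an inequality valid for any polytope. In §4 we apply it to a simplex and to a product of simplices.

Throughout, $d\ge1$ and $k=d+1$.

## 1. Faces, dual cones and the Laplace transform

**A. The setup.** Let $V$ be a finite-dimensional real vector space. Let $C\subset V$ be a closed convex polyhedral cone which has nonempty interior and contains no line. Its dual cone is

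$$C^\vee=\{\xi\in V^*:\ \xi|_C\ge0\}.$$

Fix a covector $\mathbf 1$ in the interior of $C^\vee$. Then $Q=\{y\in C:\mathbf 1(y)=1\}$ is a convex polytope, and every polytope arises in this way.

By a *face* we mean a nonempty closed face $B$ of $Q$, possibly $Q$ itself. We write $|B|=\dim B+1$ for the dimension of the cone over $B$.

For $\xi\in V^*$ put $\tau(\xi)=\min_Q\xi$. For every $u\in\mathbb R$ we have

$$\{\xi:\ \tau(\xi)\ge u\}=u\mathbf 1+C^\vee .\tag{1.1}$$

Choose a Euclidean norm on $V$ for which $Q$ lies in the unit ball, and give $V^*$ the dual norm. Then $\tau$ and the functions $\xi\mapsto\xi(q)$, $q\in Q$, are $1$-Lipschitz.

**B. The selection rule.** As in [FKS, §4C–D], we say that a covector $f$ *selects* a face $B$ if $f|_B\ge0$, that is, if $f$ lies in the cone dual to $B$.

We apply this to $f=u\mathbf 1-\xi$. No face is selected while $u<\tau(\xi)$. Just above this threshold, a point in a selected face can be chosen continuously.

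**Proposition 1.2.** *For every $\eta>0$ there is a continuous map $\lambda:V^*\to Q$ such that, for each $\xi$, the point $\lambda(\xi)$ lies in a face selected by $(\tau(\xi)+\eta)\mathbf 1-\xi$.*

*Proof:* For a nonempty set $S$ of vertices of $Q$, let $B_S$ be the smallest face containing $S$. The mean $q_S$ of the points of $S$ lies in the relative interior of $B_S$. There are finitely many $S$, so there is $\varepsilon\in(0,1)$ such that

$$q_S\in\varepsilon q+(1-\varepsilon)B_S\qquad\text{for all } S \text{ and all } q\in B_S .$$

Hence any affine function $h\ge0$ on $Q$ satisfies $h\le h(q_S)/\varepsilon$ on $B_S$.

For a vertex $v$ put $w_v(\xi)=\max\{0,\ \tau(\xi)+\varepsilon\eta-\xi(v)\}$. These numbers are continuous in $\xi$ and are not all zero. Define

$$\lambda(\xi)=\sum_v w_v(\xi)\,v\Big/\sum_v w_v(\xi).$$

Let $S=\{v:w_v(\xi)>0\}$, so that $\lambda(\xi)\in B_S$. The function $h=\xi-\tau(\xi)$ is nonnegative on $Q$, and $h(q_S)\le\varepsilon\eta$. So $h\le\eta$ on $B_S$. $\square$

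**C. Weights of faces.** For $y$ in the interior of $C$, the Laplace transform of the dual cone is

$$\mathcal L(y)=\int_{C^\vee}e^{-\xi(y)}\,d\xi .$$

Translating the cone gives

$$\int_{u\mathbf 1+C^\vee}e^{-\xi(y)}\,d\xi=e^{-u\,\mathbf 1(y)}\,\mathcal L(y),\qquad u\in\mathbb R.\tag{1.3}$$

Fix a point $a$ in the relative interior of $Q$.

**Definition 1.4.** A positive function $\rho$ on the set of faces is a *weight with defect* $\kappa\ge0$ if each face $B$ contains a point $b_B$ such that

$$\frac{\mathcal L(a+s\,b_B)}{\mathcal L(a)}\ \le\ \rho(B)\,s^{-|B|}\,e^{\kappa/s}\qquad\text{for all } s>0 .$$

**D. Products of simplices.** Let $\Delta(n)$ be the simplex with vertex set $[n]=\{1,\dots,n\}$. A face of $\Delta(n)^m$ is given by nonempty subsets $S_1,\dots,S_m\subset[n]$. We call $(j_1,\dots,j_m)$, where $j_i=\#S_i$, the *type* of the face.

**Proposition 1.5.** *Let $Q=\Delta(n)^m$, and let $a$ be its barycenter. Then*

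$$\rho(B)=\prod_{i=1}^m\Bigl(\frac{j_i}{n}\Bigr)^{j_i}$$

*is a weight with defect $m-1$.*

*Proof:* Let $V$ be the space of $m\times n$ matrices $y=(y_{il})$ with equal row sums. Let $\mathbf 1(y)$ be the common row sum, and let $C$ be the cone of nonnegative matrices in $V$.

Each covector can be written uniquely as $\xi=t\mathbf 1+\sum\xi_{il}\,y_{il}$, where every row of $(\xi_{il})$ has minimum $0$. In this expression $t=\tau(\xi)$. So $C^\vee$ is the union of $n^m$ simplicial cones with disjoint interiors. They are indexed by the positions $(l_1,\dots,l_m)$ of the zeros, and the cone with this index is spanned by $\mathbf 1$ and the $y_{il}$ with $l\ne l_i$.

Each of these spanning sets is a basis of the lattice generated by all the $y_{il}$. Normalizing $d\xi$ by this lattice, we get

$$\mathcal L(y)=\sum_{l_1,\dots,l_m}\frac1{\mathbf 1(y)}\prod_i\prod_{l\ne l_i}\frac1{y_{il}}=\frac{\mathbf 1(y)^{m-1}}{\prod_{i,l}y_{il}} .$$

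Take $b_B$ to be the barycenter of $B$. Then

$$\frac{\mathcal L(a+s\,b_B)}{\mathcal L(a)}=(1+s)^{m-1}\prod_i\Bigl(1+\frac{sn}{j_i}\Bigr)^{-j_i}\ \le\ \Bigl(1+\frac1s\Bigr)^{m-1}s^{\,m-1-\sum j_i}\,\rho(B).$$

It remains to note that $|B|=\sum j_i-m+1$ and $1+1/s\le e^{1/s}$. $\square$

## 2. Thin partitions of a convex body

**A. Generalities on cells.** Let $K\subset\mathbb R^N$ be a convex body, that is, a compact convex set with nonempty interior. Let $\mu$ be a measure on $K$ with a positive, continuous, log-concave density.

A *cell* is a convex body $P\subset K$. We denote its barycenter with respect to $\mu$ by $c_P$. A cell is *$\eta$-thin* if it lies within distance $\eta$ of an affine subspace of dimension $\min(k,N)$.

**B. Existence of partitions.** The following statement and its proof are a version of the construction in [G1], [Me], [Kl].

**Theorem 2.1.** *Let $F:K\to\mathbb R^k$ be continuous and let $\eta>0$. Then $K$ is the union of finitely many $\eta$-thin cells $P$ with disjoint interiors such that $F(c_P)$ is the same for all of them.*

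*Proof:* If $N\le k$, take the single cell $K$. So assume $N>k$.

Let $\Lambda_1,\dots,\Lambda_L$ be a list of the $(k+1)$-dimensional coordinate subspaces of $\mathbb R^N$ in which each occurs $r$ times. Consider the complete rooted binary tree of depth $L$. For a node $w$ other than the root, let $w'$ be its sibling.

Let $M$ be the set of functions $\omega$ which assign a unit vector $\omega_w\in\Lambda_l$ to each node $w$ of depth $l\ge1$, subject to $\omega_{w'}=-\omega_w$. Thus $M$ is a product of $2^L-1$ spheres $S^k$.

Each $\omega\in M$ defines cells $P_w$ as follows. The cell of the root is $K$. If the parent of $w$ has cell $P$, then

$$P_w=P\cap\{\xi:\langle\omega_w,\xi\rangle\ge h\},$$

where $h$ is the unique number for which $\mu(P_w)=\mu(P)/2$. The cells of the leaves form a partition of $K$. The theorem follows from the next two lemmas.

**Lemma 2.2.** *If $r$ is large enough, then for every $\omega$ the cells of all the leaves are $\eta$-thin.*

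*Proof of the lemma:* Let $\pi$ be the orthogonal projection onto a subspace $\Lambda$ from the list. Suppose that a cell $P$ is bisected into $P'$ and $P''$ by a hyperplane with normal in $\Lambda$. Let $\sigma$ be the largest volume of a fiber of $\pi|_P$, with $\sigma=1$ if $N=k+1$.

The cell $P$ contains the midpoints of all segments joining a largest fiber to points of $P$. Therefore

$$\operatorname{vol}P\ \ge\ 2^{-N}\,\sigma\,\operatorname{vol}\pi P .$$

Let $\beta$ be the ratio of the maximum of the density of $\mu$ to its minimum. Then

$$\sigma\operatorname{vol}\pi P''\ \ge\ \operatorname{vol}P''\ \ge\ \operatorname{vol}P/(2\beta).$$

The sets $\pi P'$ and $\pi P''$ have disjoint interiors, so

$$\operatorname{vol}\pi P'\ \le\ (1-2^{-N-1}\beta^{-1})\operatorname{vol}\pi P .$$

The other cuts do not enlarge the projection to $\Lambda$. Hence the volumes of all the $(k+1)$-dimensional coordinate projections of a leaf cell tend to $0$ as $r\to\infty$, uniformly in $\omega$ and in the leaf.

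By the Cauchy–Binet formula, the squared volume of a flat $(k+1)$-dimensional ball is the sum of the squared volumes of these projections. So for large $r$ no leaf cell contains such a ball of radius $\eta/N$.

By John's theorem, a cell contains an ellipsoid whose $N$-fold dilate about its center contains the cell. At most $k$ semi-axes of this ellipsoid have length $\ge\eta/N$. So the cell lies within distance $\eta$ of the affine span of the $k$ longest axes. $\square$

**Lemma 2.3.** *For some $\omega\in M$, the value $F(c_P)$ is the same for the cells $P$ of all the leaves.*

*Proof of the lemma:* Let $\Gamma$ be the automorphism group of the rooted tree. It has order $2^{2^L-1}$ and acts on $M$ by permuting the nodes. The action is free, because a nontrivial automorphism sends a moved node of least depth to its sibling.

Let $R$ be the vector space of functions $w\mapsto y_w\in\mathbb R^k$ on the non-root nodes such that $y_{w'}=-y_w$. Then $\dim R=\dim M$. The $\Gamma$-equivariant maps $M\to R$ are the sections of a vector bundle of rank $\dim M$ over the closed manifold $M/\Gamma$.

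Choose linear surjections $p_l:\Lambda_l\to\mathbb R^k$, and consider the equivariant map $y_w=p_l(\omega_w)$, where $l$ is the depth of $w$. It has exactly $2^{2^L-1}$ zeros, all nondegenerate, and they form one orbit. So the mod $2$ Euler number of the bundle is $1$. Hence every continuous equivariant map $M\to R$ has a zero.

The bisecting hyperplane with a given normal is unique. By induction on the depth, the indicator function of $P_w$ therefore depends continuously on $\omega$ in $L^1(\mu)$. So the barycenters are continuous in $\omega$.

Let $\Sigma_w$ be the sum of the $F(c_P)$ over the leaves descending from $w$, including $w$ itself if it is a leaf. The map $y_w=\Sigma_w-\Sigma_{w'}$ is continuous and equivariant. At a zero of this map, induction from the leaves to the root shows that all the $F(c_P)$ coincide. $\square$

Theorem 2.1 is proved.

**C. The estimate on one cell.**

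**Proposition 2.4.** *Let $P$ be an $\eta$-thin cell and let $0<\theta<1$. Let $P_\theta$ be the set of points of $P$ within distance $2\eta$ of $(1-\theta)c_P+\theta P$. Then for any linear function $\ell$ of norm at most $s$,*

$$\int_{P_\theta}e^{\ell(\xi)-\ell(c_P)}\,d\mu(\xi)\ \ge\ \theta^k\,e^{-2s\eta}\,\mu(P).$$

*Proof:* We may assume $\mu(P)=1$. Let $\pi$ be the orthogonal projection onto the affine subspace in the definition of thinness, and let $k'\le k$ be the dimension of that subspace.

The measure $\pi_*(\mu|_P)$ has a bounded density $g$, which is positive in the relative interior of $\pi P$. Marginals of log-concave densities are log-concave [Pr], so $g$ is log-concave. Let $Z$ be a random point with density $g$. Its mean is $\zeta_0=\pi c_P$. The variable $\log g(Z)$ is integrable, since $g$ is bounded and has compact support.

Put $H(\zeta)=(1-\theta)\zeta_0+\theta\zeta$. Concavity of $\log g$, followed by Jensen's inequality $\log g(\zeta_0)\ge\mathbb E\log g(Z)$, gives

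$$\mathbb E\log g(HZ)\ \ge\ (1-\theta)\log g(\zeta_0)+\theta\,\mathbb E\log g(Z)\ \ge\ \mathbb E\log g(Z).$$

Also $\mathbb E\,\ell(HZ)=\ell(\zeta_0)$. Changing variables and applying Jensen's inequality to the exponential, we get

$$\int_{H(\pi P)}e^{\ell(\zeta)-\ell(\zeta_0)}g(\zeta)\,d\zeta
=\theta^{k'}\,\mathbb E\Bigl[e^{\ell(HZ)-\ell(\zeta_0)}\,\frac{g(HZ)}{g(Z)}\Bigr]\ \ge\ \theta^{k'}\ \ge\ \theta^k .$$

Now let $\xi\in P$ satisfy $\pi\xi\in H(\pi P)$. Then $\pi\xi=\pi\xi'$ for some $\xi'\in(1-\theta)c_P+\theta P\subset P$. The projection moves points of $P$ by at most $\eta$, so $|\xi-\xi'|\le2\eta$ and $\xi\in P_\theta$. For the same reason,

$$\ell(\xi)-\ell(c_P)\ \ge\ \ell(\pi\xi)-\ell(\zeta_0)-2s\eta .$$

Exponentiating and integrating over these $\xi$ gives the claim. $\square$

## 3. Fibers in terms of dual cones

**A. The general result.** We return to the setup of §1. Given a map $\phi:Q\to\mathbb R^d$, we say that a face $B$ *covers* a point $x$ if $x\in\phi(B)$.

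**Theorem 3.1.** *Let $\rho$ be a weight with defect $\kappa$, and let $\phi:Q\to\mathbb R^d$ be continuous. Then there is a point $x\in\mathbb R^d$ such that*

$$\sum_{B\text{ covers }x}\rho(B)\,z^{|B|}\ \ge\ \Bigl(\frac{z}{1+(1+\kappa)z}\Bigr)^{d+1}\qquad\text{for all } z>0 .$$

**B. Choice of the point.** Let $\mu$ be the probability measure on $C^\vee$ with density $e^{-\xi(a)}/\mathcal L(a)$. Fix $\eta\in(0,1)$. Choose $T$ so large that the convex body $K=\{\xi\in C^\vee:\xi(a)\le T\}$ has $\mu(K)\ge1-\eta$.

Take $\lambda$ from Proposition 1.2, and apply Theorem 2.1 to the map

$$F:K\to\mathbb R^d\times\mathbb R=\mathbb R^k,\qquad F(\xi)=\bigl(\phi(\lambda(\xi)),\ \tau(\xi)\bigr).$$

We get a partition of $K$ into $\eta$-thin cells $P$ with a common value $F(c_P)=(x,t)$. Here $t\ge0$, since $c_P\in C^\vee$.

For each cell $P$, Proposition 1.2 gives a face $B_P$ which contains $\lambda(c_P)$ and is selected by $(t+\eta)\mathbf 1-c_P$. Thus

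$$B_P\text{ covers }x,\qquad c_P\ge t\ \text{ on }Q,\qquad c_P\le t+\eta\ \text{ on }B_P.\tag{3.2}$$

Let $m_B$ be the total measure of the cells $P$ with $B_P=B$. Then $\sum_Bm_B\ge1-\eta$, and $m_B=0$ unless $B$ covers $x$.

**C. The mass attached to one face.** Given $z>0$, put

$$\theta=\frac z{1+(1+\kappa)z},\qquad \alpha=1-(1+\kappa)\theta .$$

Then $0<\theta<1$, $\alpha>0$ and $\theta/\alpha=z$.

**Proposition 3.3.** *For every face $B$ we have $\ \theta^k\,m_B\le e^{5\eta/\theta}\,\rho(B)\,z^{|B|}$.*

*Proof:* Write $j=|B|$, $b=b_B$ and $t'=(1-\theta)t-2\eta$. Let $P$ be a cell with $B_P=B$.

Since $P\subset C^\vee$, the middle statement of (3.2) shows that $\tau\ge(1-\theta)t$ on $(1-\theta)c_P+\theta P$. The function $\tau$ is $1$-Lipschitz, so (1.1) gives

$$P_\theta\ \subset\ t'\mathbf 1+C^\vee .$$

For $s>0$, apply Proposition 2.4 to $\ell(\xi)=-s\,\xi(b)$. Since $c_P(b)\le t+\eta$, we obtain

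$$\theta^k\mu(P)\ \le\ \frac{e^{s(t+3\eta)}}{\mathcal L(a)}\int_{P\cap(t'\mathbf 1+C^\vee)}e^{-\xi(a+sb)}\,d\xi .$$

Neither the integrand nor the translated cone depends on $P$, and the cells have disjoint interiors. Summing over $P$ and using (1.3) and Definition 1.4, we get

$$\theta^km_B\ \le\ e^{s(t+3\eta)-(1+s)t'}\,\frac{\mathcal L(a+sb)}{\mathcal L(a)}
\ \le\ \rho(B)\,s^{-j}\exp\Bigl(s(\theta t+5\eta)-t'+\frac\kappa s\Bigr).$$

Put $u=t+5\eta/\theta>0$ and choose $s=j/(\theta u)$. Then

$$s(\theta t+5\eta)=j,\qquad -t'\le-(1-\theta)u+\frac{5\eta}\theta,\qquad \frac\kappa s\le\kappa\theta u .$$

Therefore

$$\theta^km_B\ \le\ e^{5\eta/\theta}\,\rho(B)\,\theta^j\Bigl(\frac{eu}j\Bigr)^je^{-\alpha u}.$$

The inequality $ev\le e^v$ at $v=\alpha u/j$ gives $(eu/j)^je^{-\alpha u}\le\alpha^{-j}$. Since $\theta/\alpha=z$, the claim follows. $\square$

**D. Proof of Theorem 3.1.** The point $x=x_\eta$ chosen in §3B does not depend on $z$. Summing Proposition 3.3 over the faces which cover it, we get

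$$\sum_{B\text{ covers }x_\eta}\rho(B)\,z^{|B|}\ \ge\ (1-\eta)\,e^{-5\eta/\theta}\,\theta^k\qquad\text{for all } z>0 .$$

There are only finitely many families of faces. So along some sequence $\eta\to0$, the family of faces covering $x_\eta$ is constant. Any point $x_\eta$ from this sequence satisfies the theorem. $\square$

## 4. Applications to heavily covered points

**A. General position.** In Theorem 3.1, the faces of dimension greater than $d$ become negligible as $z\to0$. The next lemma controls the faces of dimension less than $d$.

**Lemma 4.1.** *Let $X$ be a finite simplicial complex and let $\phi:X\to\mathbb R^d$ be continuous. There is a continuous map $\psi:X\to\mathbb R^d$ with the following properties.*

*(a) If some faces of $X$ cover a common point under $\psi$, then they cover a common point under $\phi$.*

*(b) For each $x\in\mathbb R^d$ there is a set $Y_x$ of at most $d^2$ vertices which meets every face of dimension less than $d$ covering $x$ under $\psi$.*

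*Proof:* There are finitely many families of faces, and faces are compact. So (a) holds whenever $\psi$ is uniformly close enough to $\phi$.

Choose such a $\psi$ which is affine on the simplices of a fine subdivision of $X$ and has generic values at its vertices. Take $d+1$ pairwise disjoint simplices of the subdivision, each of dimension less than $d$. Their images lie in $d+1$ hyperplanes in general position, so they have no common point.

Hence at most $d$ pairwise disjoint faces of $X$ of dimension less than $d$ can cover $x$. Let $Y_x$ be the set of vertices of a maximal family of such faces. $\square$

**B. The uncolored result.**

**Theorem 4.2.** *Let $n\ge d+1$, and let $\phi$ be a continuous map from the $d$-skeleton of $\Delta(n)$ to $\mathbb R^d$. Then some point is covered by at least*

$$\frac{(d+1)!}{(d+1)^{d+1}}\binom n{d+1}$$

*faces of dimension $d$.*

*Proof:* Let $p(\phi)$ be the largest proportion of the $d$-faces covering one point, and let $p_n$ be the infimum of $p(\phi)$ over all $\phi$. We first show that $\liminf p_n\ge k!/k^k$.

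Extend $\phi$ to $\Delta(n)$ by Tietze's theorem, and take $\psi$ from Lemma 4.1. Apply Theorem 3.1 to $\psi$, with the weight of Proposition 1.5 for $m=1$. We get a point $x$ such that

$$\sum_{j\ge1}D_j\Bigl(\frac jn\Bigr)^jz^j\ \ge\ \Bigl(\frac z{1+z}\Bigr)^k,$$

where $D_j$ is the number of faces with $j$ vertices which cover $x$ under $\psi$. Fix $z\in(0,\tfrac1{2e}]$ and split the sum into three parts.

- For $j<k$, Lemma 4.1(b) gives $D_j\le d^2n^{j-1}$. These terms contribute $O_d(1/n)$.
- For $j>k$, we have $D_j(j/n)^j\le j^j/j!\le e^j$. These terms contribute at most $2(ez)^{k+1}$.
- For $j=k$, Lemma 4.1(a) gives $D_k\le p(\phi)\,n^k/k!$.

Dividing by $z^k$, we obtain

$$\frac{k^k}{k!}\,p(\phi)\ \ge\ (1+z)^{-k}-2e^{k+1}z-O_d\bigl(z^{-k}/n\bigr),$$

uniformly in $\phi$. Letting $n\to\infty$ and then $z\to0$ gives $\liminf p_n\ge k!/k^k$.

Now fix $n$ and $\phi$. Choose a map $[nr]\to[n]$ whose fibers all have $r$ elements, and let $\phi_r$ be the composite of the induced simplicial map with $\phi$.

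Take a uniformly random $k$-subset of $[nr]$, project it to $[n]$, and complete the image at random to a $k$-subset. By symmetry, the result is a uniformly random $k$-subset of $[n]$. If the first subset covers a point under $\phi_r$, then the second covers that point under $\phi$. So $p(\phi)\ge p(\phi_r)\ge p_{nr}$ for all $r$. Letting $r\to\infty$ proves the theorem. $\square$

**Corollary 4.3.** *For every $d\ge1$ we have $c_d=c_d^{\rm top}=(d+1)!/(d+1)^{d+1}$.*

*Proof:* A set of $n$ points defines an affine map $\Delta(n)\to\mathbb R^d$, so Theorem 4.2 gives the lower bound for both constants.

By [BMN], for each $d\ge2$ and each $n$ there are $n$ points in $\mathbb R^d$ such that no point of $\mathbb R^d$ lies in more than $(n/(d+1))^{d+1}+O(n^d)$ of the $d$-simplices they span. For $d=1$, any $n$ distinct points have this property. This gives the matching upper bound. $\square$

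**C. The colored result.** Let $W_0,\dots,W_d$ be nonempty finite sets. The $d$-faces of the join $J=W_0*\dots*W_d$ are obtained by choosing one vertex in each $W_i$.

**Theorem 4.4.** *For every continuous map $\phi:J\to\mathbb R^d$, some point is covered by at least $4^{-d}\,\#W_0\cdots\#W_d$ faces of dimension $d$.*

*Proof:* Let $p$ be the largest proportion of the $d$-faces covering one point. Composing $\phi$ with the simplicial map induced by maps $[n]\to W_i$ with equal fibers does not change $p$. So we may assume that each $W_i$ is a copy of $[n]$, with $n$ as large as we wish. Take $\psi:J\to\mathbb R^d$ from Lemma 4.1.

Let $Q=\Delta(n)^{d+1}$, with factors indexed by $0,\dots,d$. For $y=(y_{il})\in Q$ put

$$\gamma_{il}=\max\Bigl\{0,\ y_{il}-\max_{l'\ne l}y_{il'}\Bigr\},\qquad \gamma_i=\sum_l\gamma_{il}\in[0,1].$$

For each $i$, at most one $\gamma_{il}$ is nonzero. If the $i$th component of $y$ is a vertex of $\Delta(n)$, then $\gamma_i=1$. On the $d$-skeleton of $Q$ this happens for at least one $i$.

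Give the vertex $l\in W_i$ the coefficient $\gamma_{il}\prod_{i'<i}(1-\gamma_{i'})$. The sum of these coefficients is $1-\prod_i(1-\gamma_i)$, which equals $1$ on the $d$-skeleton. So they define a continuous map $\chi$ from the $d$-skeleton of $Q$ to $J$. It sends the face $(S_0,\dots,S_d)$ into $S_0*\dots*S_d$.

Extend $\psi\circ\chi$ continuously to $Q$. Let $x$ be the point given by Theorem 3.1 for the weight of Proposition 1.5, which has defect $d$.

Since $j^j/j!\le e^{j-1}$, the total weight of all the faces of one type of dimension $q$ is

$$\prod_i\binom n{j_i}\Bigl(\frac{j_i}n\Bigr)^{j_i}\ \le\ e^{q}.$$

There are at most $\binom{q+d}d\le2^{q+d}$ types of dimension $q$. Fix $z\in(0,\tfrac1{4e}]$ and split the sum in Theorem 3.1 into three parts.

- The faces of dimension greater than $d$ contribute at most $\sum_{q>d}2^d(2e)^qz^{q+1}=O_d(z^{k+1})$.
- Consider a face of dimension at most $d$ whose type is not $(2,\dots,2,1)$. It has $j_i=1$ for some $i<d$, so $\chi$ maps it into the $(d-1)$-dimensional complex $S_0*\dots*S_{d-1}$. If it covers $x$, then one of the sets $S_0,\dots,S_{d-1}$ meets $Y_x$. This holds for a proportion $O_d(1/n)$ of the faces of each such type. So these faces contribute $O_d(1/n)$.
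- A face of type $(2,\dots,2,1)$ has weight $4^dn^{-2d-1}$. If it covers $x$, then $S_0*\dots*S_d$ contains a $d$-face of $J$ which covers $x$ under $\psi$. There are at most $p\,n^{d+1}$ such $d$-faces, and each arises from at most $n^d$ faces of this type. So these faces contribute at most $4^dp\,z^k$.

Dividing by $z^k$, we obtain

$$4^dp\ \ge\ (1+kz)^{-k}-O_d(z)-O_d\bigl(z^{-k}/n\bigr).$$

Letting $n\to\infty$ and then $z\to0$ gives $p\ge4^{-d}$. $\square$

**D. Passage to measures.**

**Corollary 4.5.** *Let $X_0,\dots,X_d$ be independent random points in $\mathbb R^d$. Then there is $x\in\mathbb R^d$ such that*

$$\mathbb P\bigl(x\in\operatorname{conv}\{X_0,\dots,X_d\}\bigr)\ \ge\ 4^{-d}.$$

*If the $X_i$ are identically distributed, the right side can be replaced by $(d+1)!/(d+1)^{d+1}$, and this constant is best possible.*

*Proof:* Let $c$ be the constant in question. Approximate the law of each $X_i$ weakly by uniform measures $\nu_{i,n}$ on multisets of $n$ points. In the identically distributed case, use the same measures for all $i$. The set

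$$\Omega=\{(x,q_0,\dots,q_d):\ x\in\operatorname{conv}\{q_0,\dots,q_d\}\}$$

is closed. Theorem 4.4, respectively Theorem 4.2, gives points $x_n$ such that

$$(\delta_{x_n}\otimes\nu_{0,n}\otimes\dots\otimes\nu_{d,n})(\Omega)\ \ge\ c-o(1).$$

By tightness, there is a ball of measure greater than $1-c/(2k)$ for all the $\nu_{i,n}$. A point outside this ball is covered with probability less than $c/2$, so the $x_n$ eventually lie in the ball. Pass to a subsequence with $x_n\to x$. The measure of a closed set is upper semicontinuous under weak convergence, so $x$ satisfies the inequality.

The uniform measures on the point sets of [BMN] show that the second constant cannot be increased. $\square$

**Remark 4.6.** The same examples show that the best constant in Theorem 4.4 is at most $(d+1)!/(d+1)^{d+1}$. So it lies between $4^{-d}$ and $e^{-(1+o(1))d}$. We do not know its exact value for $d\ge3$.
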